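\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\qed{\hfill \rule{.5em}{1em} \medskip}
\def\pf{\noindent{\bf Proof: }}
\def\CP{{\mathbb{CP}}}
\def\Ric{\mathop{\rm Ric}\nolimits}
\def\cH{{\cal H}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\begin{document}

\begin{center}
{\Large\bf Which K\"ahler metrics on minimal ruled surfaces\\[2mm]
are Yamabe minimizers?}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
It is proved that a K\"ahler metric on a minimal ruled surface of genus zero is a Yamabe minimizer if and only if it is a product of round spheres with area ratio in $[\frac12,2]$, and that it is then, up to scale, the only metric of constant scalar curvature in its conformal class. This settles a conjecture of Petean and shows that the Yamabe invariant of $S^2\times S^2$ exceeds that of $\CP_2$. In positive genus the minimizers form an interval, whose endpoint is bounded explicitly from both sides.
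\end{abstract}

\section{Introduction}

Let $E$ be a holomorphic bundle of rank two over a compact Riemann surface $\Sigma$. The surfaces $M={\mathbb P}(E)$ are the {\it minimal ruled surfaces}. Fix a compatible metric $h$ on $\Sigma$ of constant curvature $\kappa\in\{1,0,-1\}$. The bundle $E$ is {\it polystable} (quasi-stable in \cite{tf}) if it is stable or a sum of two line bundles of equal degree. For such $E$, the theorem of Narasimhan and Seshadri \cite{ns} presents $M$ as a flat $S^2$ bundle with structure group $SO(3)$. Hence $M$ carries K\"ahler metrics $g_\tau$, $\tau>0$, which are locally the product of the unit sphere with $(\Sigma,\tau h)$. Their scalar curvature is $s=2(1+\kappa/\tau)$.

A metric $g$ on a compact four-manifold is a {\it Yamabe minimizer} if it minimizes the total scalar curvature, divided by the square root of the volume, in its conformal class. The minimum is the {\it Yamabe constant} $Y_{[g]}$. It is always attained, and minimizers have constant scalar curvature \cite{lp}. T{\o}nnesen-Friedman \cite{tf} showed that a K\"ahler Yamabe minimizer on $M$ is locally a product and forces $E$ to be polystable, the case $s\le0$ being due to Burns and de Bartolomeis \cite{bdb} and LeBrun \cite{leb95}. The minimizing hypothesis was later removed.

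\begin{theorem}\label{csck}
{\bf (Apostolov, T{\o}nnesen-Friedman \cite{atf})}
The surface ${\mathbb P}(E)$ has a K\"ahler metric of constant scalar curvature if and only if $E$ is polystable. Up to scaling and biholomorphism, every such metric is one of the $g_\tau$.
\end{theorem}

The remaining problem is to decide which $g_\tau$ are minimizers. In genus zero polystability means $M=\CP_1\times\CP_1$, and the following is known.

\begin{theorem}\label{known}
{\bf (Obata \cite{ob}, B\"ohm, Wang, Ziller \cite{bwz} and Petean \cite{pet})}
On $\CP_1\times\CP_1$ the metric $g_\tau$ is a Yamabe minimizer for $\tau$ in some neighbourhood of $1$. It is not one for $\tau\notin[\frac12,2]$.
\end{theorem}

The neighbourhood comes from a compactness argument and is not explicit. The interval $[\frac12,2]$ is where the necessary condition $\lambda_1\ge s/3$ on the first eigenvalue holds. Petean \cite{pet} conjectured that throughout this interval $g_\tau$ is a minimizer, and indeed the only metric of constant scalar curvature in its conformal class, up to scale. LeBrun \cite{leb21,leb23} has drawn attention to the question in connection with the Yamabe invariant of $S^2\times S^2$.

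In this paper we prove both parts of this conjecture, endpoints included. This classifies the K\"ahler Yamabe minimizers in genus zero (Theorem \ref{main}) and raises the known lower bound for the Yamabe invariant of $S^2\times S^2$ from $16\pi$ \cite{bwz,via} to $12\sqrt2\pi$. We also show that the condition $\lambda_1\ge s/3$ fails to be sufficient in every positive genus. There the minimizers are the $g_\tau$ with $\tau\le\tau_*$. We bound $\tau_*$ from both sides, but do not determine it.

\section{Hessians on a Product of Spheres}

From now on all integrals and $L^p$ norms refer to the Riemannian measure normalized to total mass one, and $\|\cdot\|=\|\cdot\|_2$. Laplacians are non-positive, and a subscript $0$ on a tensor denotes its traceless part.

Let $(S_1,h_1)$ and $(S_2,h_2)$ be unit two-spheres, with connections $\nabla_i$ and Laplacians $\Delta_i$. In Sections 2--4 we work on $S_1\times S_2$ with
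\[
g=a^{-1}h_1+b^{-1}h_2,\qquad a+b=3,\qquad 1\le b\le a\le2 .
\]
These are the products with area ratio in $[1,2]$, scaled so that $s=6$. We have $\Delta=a\Delta_1+b\Delta_2$. Put $D=b\Delta_2-a\Delta_1$ and
\[
|Hv|^2=a^2|(\nabla_1^2v)_0|^2+b^2|(\nabla_2^2v)_0|^2+2ab|\nabla_1\nabla_2v|^2,
\]
the norms on the right being those of the unit spheres. Splitting the Hessian into blocks gives
\begin{equation}\label{split}
|(\nabla^2v)_0|^2=|Hv|^2+\tfrac14(Dv)^2,\qquad
\langle\Ric_0,\nabla^2v\rangle=-\tfrac12(a-b)Dv .
\end{equation}

Let $\Pi$ be the orthogonal projection of $L^2$ whose kernel is spanned by the constants and the linear functions on the two factors. A smooth function $v$ with $\int v=1$ can be written as
\begin{equation}\label{dec}
v=v_0+r,\qquad v_0=1+p+q,\qquad p=\alpha y,\qquad q=\beta x,\qquad r=\Pi v .
\end{equation}
Here $\alpha,\beta\ge0$, and $x,y$ are suitably rotated coordinate functions on $S_1,S_2$. They are independent and uniformly distributed in $[-1,1]$. We set
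\[
N=\alpha^2,\qquad K=\beta^2,\qquad \rho=\|r\| .
\]
On spherical harmonics of bidegree $(l,k)$ the operator $-\Delta$ has eigenvalue $\lambda_{lk}=al(l+1)+bk(k+1)$. Only bidegrees with $l+k\ge2$ occur in $r$, and these have $\lambda_{lk}\ge6$.

\begin{lemma}\label{hess}
$\rho^2\le\frac13\left(\int|Hv|\right)^2$ and $\|\Delta r\|^2\le3\int|Hv|^2$.
\end{lemma}

\pf
A domain of normalized area $m$ in the unit sphere has normalized perimeter at least $\sqrt{m(1-m)}$, which is the standard deviation of its indicator function. By the classical coarea argument,
\begin{equation}\label{iso}
\Big\|f-\int f\Big\|\le\int|\nabla f|\qquad\mbox{on }S^2 .
\end{equation}
Minkowski's inequality extends this to vector-valued $f$. Write $r=r_1+r_2+r_{12}$, where $r_i$ is a function on $S_i$ and $r_{12}$ has mean zero over each factor. Apply (\ref{iso}) on $S_1$, exchange the order of the norms by Minkowski's inequality, and apply (\ref{iso}) on $S_2$. This gives $\|r_{12}\|\le\int|\nabla_1\nabla_2v|$.

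Let $e_{kj}$ be an orthonormal basis of the harmonics of degree $k\ge2$ on $S_2$. By Bochner's formula the tensors $T_{kj}=(\nabla_2^2e_{kj})_0$ are orthogonal, with $\|T_{kj}\|^2=n_k=\frac12(k-1)k(k+1)(k+2)$. So the coefficients of $r_2$ are $n_k^{-1}\int\langle(\nabla_2^2v)_0,T_{kj}\rangle$. The isotropy group of a point acts irreducibly on the plane of traceless symmetric tensors $S$ there, whence $\sum_j\langle S,T_{kj}\rangle^2=\frac12(2k+1)n_k|S|^2$. Moreover
\[
\sum_{k\ge2}\frac{2k+1}{2n_k}=\sum_{k\ge2}\Big(\frac1{(k-1)(k+1)}-\frac1{k(k+2)}\Big)=\frac13 .
\]
Minkowski's inequality now yields $\|r_2\|^2\le\frac13(\int|(\nabla_2^2v)_0|)^2$, and likewise for $r_1$. As $a,b\ge1$ and $2ab\ge3$, adding the three estimates and using Minkowski's inequality once more proves the first claim.

The quadratic form $\int|Hv|^2$ is diagonal with respect to bidegree. Its eigenvalue is
\[
(\tfrac12A^2-aA)+(\tfrac12B^2-bB)+2AB,\qquad A=al(l+1),\quad B=bk(k+1).
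\]
Let $l+k\ge2$. The first bracket is at least $\frac13A^2$ if $l\ne1$. If $l=1$ it vanishes and $A\le2B$. In both cases it is at least $\frac13A^2-\frac23AB$. The second bracket is treated in the same way, so the eigenvalue is at least $\frac13(A+B)^2$.
\qed

\section{The Sobolev Inequality}

Since $s=6$, the next theorem says that $g$ is a Yamabe minimizer. The proof starts from an integrated Bochner formula, as in \cite{bvv}. The new step is to test the resulting identity against the linear part of the reciprocal of the conformal factor, reflected in one sphere.

\begin{theorem}\label{sob}
For all $f\in H^1(S_1\times S_2)$,
\[
\|f\|_4^2\le\int\left(f^2+a|\nabla_1f|^2+b|\nabla_2f|^2\right).
\]
\end{theorem}

\pf
By symmetry and convex combination it is enough to treat $(a,b)=(2,1)$. Let $u>0$ minimize the right hand side subject to $\|u\|_4=1$, with minimum $C\le1$. Then $-\Delta u+u=Cu^3$, so $\int(1-\Delta u/u)^2=C^2$. This last relation is unchanged when we rescale $u$ so that $v=1/u$ has $\int v=1$.

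With $w=\log u$ we have $u\nabla^2v=dw\otimes dw-\nabla^2w$. Bochner's formula and $\int\nabla^2w(\nabla w,\nabla w)=-\frac12\int|\nabla w|^2\Delta w$ give
\[
\int u^2|(\nabla^2v)_0|^2=\frac34\int(\Delta u/u)^2-\int\Ric(\nabla w,\nabla w).
\]
Also $\int\Delta u/u=\int|\nabla w|^2$ and $\int\Ric(\nabla w,\nabla w)=\int(\frac32|\nabla w|^2-\frac12uDv)$. Setting $R=\int u^2|Hv|^2$, we obtain from (\ref{split})
\begin{equation}\label{boch}
\int(1-uDv)^2+4R=3C^2-2\le1 .
\end{equation}

Decompose $v$ as in (\ref{dec}), and put $\xi=N+K$ and $\ell=1+p-q$. Since $Dp=-2p$ and $Dq=4q$, we have $\int v\ell\,(1-uDv)=1+\xi$. By (\ref{boch}) and the Cauchy-Schwarz inequality,
\begin{equation}\label{cs}
(1+\xi)^2\le(1-4R)\int v^2\ell^2 .
\end{equation}
We expand $v^2=v_0^2+2v_0r+r^2$. From $v_0\ell=(1+p)^2-q^2$ we get
\[
\int v_0^2\ell^2=1+2N+\tfrac15N^2-\tfrac23K-\tfrac29NK+\tfrac15K^2\le(1+\xi)^2-\tfrac45\xi^2 .
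\]
The quadratic and cubic parts of $v_0\ell^2$ are $3p^2-2pq-q^2$ and $p^3-pq^2+q^3-p^2q$. Hence
\[
\|\Pi(v_0\ell^2)\|^2\le\tfrac45\xi^2+\tfrac17\xi^3\le\tfrac45\xi^2(1+\xi),
\]
and so $2\int v_0\ell^2r\le\frac25\xi^2+2(1+\xi)\rho^2$. Finally $\ell^2\le3(1+\xi)$. With $\epsilon=\rho^2/(1+\xi)$ we conclude that
\[
\int v^2\ell^2\le(1+\xi)^2(1+5\epsilon)-\tfrac25\xi^2 .
\]

Lemma \ref{hess} gives $\rho^2\le\frac13R\int v^2$. As $R\le\frac14$ and $\int v^2=1+\frac13\xi+\rho^2$, it follows that $\int v^2\le\frac{12}{11}(1+\xi)$, and then that $4R\ge11\epsilon$. Now (\ref{cs}) forces first $\epsilon=0$ and then $\xi=0$. Thus $u$ is constant and $C=1$.
\qed

\section{Conformal Metrics of Constant Scalar Curvature}

Suppose now only that $u^2g$ has constant scalar curvature, that is,
\[
-\Delta u+u=Cu^3,\qquad u>0 .
\]
Then $C>0$. We shall prove that $u$ is constant. For $a=b$ this is Obata's theorem \cite{ob}, so assume $a>b$. Scale $u$ so that $v=1/u$ has $\int v=1$, and use the notation of (\ref{dec}). The equation will bound
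\[
\mu=\int u-1
\]
from above, and Obata's identity will bound it from below. Decimal constants are rounded in the safe direction.

The equation reads $v\Delta v=2|\nabla v|^2-v^2+C$. Put $m_k=\int v^k$ and $d_k=\int v^{k-2}|\nabla v|^2$. Multiplying by $v^{k-2}$ and integrating gives
\begin{equation}\label{mom}
(k+1)d_k=m_k-Cm_{k-2} .
\end{equation}
Let
\[
V=m_2-1,\qquad \eta=\int(v-1)^3,\qquad z=(b-1)N,\qquad \gamma=1-C<1 .
\]
By (\ref{mom}) with $k=2$,
\begin{equation}\label{gam}
\gamma=3d_2-V=\tfrac53N+\gamma',\qquad
\gamma'=2z+\tfrac13(6a-1)K+3\|\nabla r\|^2-\rho^2 .
\end{equation}
Consequently $\gamma'\ge0$ and
\begin{equation}\label{range}
\tfrac53N+\tfrac83K+17\rho^2\le\gamma<1,\qquad 5V\le\gamma,\qquad \alpha+\beta\le\sqrt\gamma .
\end{equation}

\begin{lemma}\label{apriori}
With $\hat v=\max v$,
\[
\hat v^2\le3+\tfrac95\gamma,\qquad
\eta\le\tfrac35\gamma\rho+(\hat v-1+2\sqrt\gamma)\rho^2,\qquad
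m_3\le1+\tfrac35\gamma+\tfrac9{400}\gamma^2 .
\]
In particular $\hat v\le2.2$ and $m_3\le1.63$.
\end{lemma}

\pf
We use Moser's iteration. Theorem \ref{sob} for $v^{k/2}$, together with (\ref{mom}), gives
\[
m_{2k}^{1/2}\le m_k+\frac{k^2}4d_k\le\frac{(k+2)^2}{4(k+1)}m_k .
\]
So $(1+\frac k2)^{2/k}\|v\|_k$ does not increase when $k$ is doubled. Starting at $k=4$ we find $\hat v^2\le3\|v\|_4^2\le3(m_2+d_2)=3+4V+\gamma$, which proves the first bound.

Next, $\eta=3\int(p+q)^2r+\int(v-1+2p+2q)r^2$, and (\ref{range}) implies
\[
\|\Pi(p+q)^2\|^2=\tfrac4{45}(N^2+5NK+K^2)\le\tfrac1{25}\gamma^2 .
\]
This proves the second bound, and so $\eta\le0.6\gamma\rho+3.2\rho^2$. Also $3V=N+K+3\rho^2\le0.6\gamma-7.2\rho^2$. Hence $m_3=1+3V+\eta\le1+0.6\gamma+0.6\gamma\rho-4\rho^2$, and we maximize over $\rho$.
\qed

\begin{lemma}\label{upper}
With $\delta=0.34\sqrt\gamma$,
\begin{equation}\label{up}
C\mu\le\tfrac15\gamma+\tfrac12\eta\qquad\mbox{and}\qquad
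(1-\delta)\mu\le\gamma\left(\tfrac15C+\delta\right).
\end{equation}
In particular $\mu\le0.52$.
\end{lemma}

\pf
By (\ref{mom}), $2d_1=\gamma-C\mu$, $3d_2=\gamma+V$ and $4d_3=\gamma+3V+\eta$. From $1/v\ge2-v$ we get $d_1\ge2d_2-d_3$. This says $C\mu\le\frac16(\gamma+V)+\frac12\eta$, and the first inequality follows.

For the second let $\psi=(1-\Delta)^{-1}(v-1)$ and $\nu=C(u^3-4+3v)$. By convexity $\nu\ge0$, and $\int\nu=\mu+\gamma$. Therefore
\[
\mu=-\int u(v-1)=-\int Cu^3\psi\le(\mu+\gamma)\max|\psi|+3C\int(v-1)\psi .
\]
If $v_{lk}$ are the components of $v-1$, then $\gamma=\sum(3\lambda_{lk}-1)\|v_{lk}\|^2$ by (\ref{gam}). As $\lambda_{lk}\ge2$, this gives $\int(v-1)\psi\le\gamma/15$. Since $v_{lk}^2\le(2l+1)(2k+1)\|v_{lk}\|^2$ pointwise, it also gives $\psi^2\le Z\gamma$, where
\[
Z=\sum_{(l,k)\ne(0,0)}(2l+1)(2k+1)F(\lambda_{lk}),\qquad
F(\lambda)=\frac1{(1+\lambda)^2(3\lambda-1)} .
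\]
The sum is convex and symmetric in $(a,b)$, hence largest at $(2,1)$. For $\lambda\ge4$ we have $F(\lambda)\le\frac13(\lambda+\frac12)^{-3}$. The midpoint inequality on the intervals $[k^2,(k+1)^2]$ then shows
\[
\sum_{k\ge j}(2k+1)F(A+k(k+1))\le\frac1{6(A+j^2)^2}\qquad\mbox{if }A+j(j+1)\ge4 .
\]
Take $A=2l(l+1)$, with $j=3$ for $l=0$, $j=2$ for $l=1$ and $j=0$ for $l\ge2$. Adding the four remaining terms,
\[
Z\le\tfrac1{486}+\tfrac1{128}+\tfrac1{96}+\tfrac1{15}+\tfrac5{833}+\tfrac3{275}+\tfrac9{833}<0.115<0.34^2 .
\]
So $|\psi|\le\delta$, which proves the second inequality. Its right hand side increases with $\gamma\in[0,1]$, whence $\mu\le0.34/0.66$.
\qed

We turn to the lower bound. Put
\[
\cH=\int u^3|Hv|^2,\qquad \sigma=\frac1{a-b}\ge1,\qquad L=1-2\sigma D .
\]
The traceless Ricci tensor of $u^2g$ is $\Ric_0+2u(\nabla^2v)_0$ (\cite{besse}, (1.161b)). By the contracted Bianchi identity, $u^2$ times this tensor is divergence free with respect to $g$. Following Obata, we pair it with $\nabla^2v$. By (\ref{split}) the result is
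\[
\cH+\frac14\int u^3(Dv)^2=\frac1{4\sigma}\int u^2Dv,
\]
or equivalently $1+\mu=16\sigma^2\cH+\int u^3(Lv)^2$. Hence for every smooth function $\ell$ and every constant $c$,
\begin{equation}\label{obata}
1+\mu\ge16\cH+2c\int\ell\,Lv-c^2\int v^3\ell^2 .
\end{equation}
Lemma \ref{hess} gives $\rho^2\le\frac13m_3\cH$ and $\|\Delta r\|^2\le3\hat v^3\cH$. Using $\|\nabla r\|^2\le\rho\|\Delta r\|$ in (\ref{gam}), we record
\begin{equation}\label{rem}
\rho^2\le\tfrac13m_3\cH,\qquad
\gamma'\le2z+\tfrac{11}3K+3\sqrt{m_3\hat v^3}\,\cH,\qquad \rho\le0.176 .
\end{equation}
The last bound follows from the first, because (\ref{obata}) with $\ell=1$ and $c=1/m_3$ gives $16\cH\le1.52-1/1.63<0.907$.

\begin{lemma}\label{test}
The function $\ell=1-2N+2p-q$ satisfies
\begin{align*}
\int\ell\,Lv&\ge1+\tfrac43N+\tfrac83z+\tfrac73K,\\
\int v^3\ell^2&\le1+\tfrac73N-4.8N^2+2.4N^3+2.2K+17\rho^2+4.67N(1-N)\sqrt{m_3\cH} .
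\end{align*}
\end{lemma}

\pf
The first line holds because $Lp=(1+4\sigma b)p$ and $Lq=(1-4\sigma a)q$, where $\sigma\ge1$ and $\sigma a\ge2$. For the second we write
\[
v^3=v_0^3+3v_0^2r+(v+2v_0)r^2
\]
and treat the three terms in turn. By (\ref{range}), $N\le0.6$ and $K\le\frac38(1-\frac53N)$.

{\it The term without $r$.} Direct integration gives
\[
\int v_0^3\ell^2=1+\tfrac73N-4.8N^2+2.4N^3+K\left[\tfrac13(8N^2-N-2)+\tfrac15(1+4N)K\right].
\]
With $K$ replaced by its upper bound the square bracket is convex in $N$. Checking $N=0$ and $N=0.6$ shows that it is at most $0.1$.

{\it The term linear in $r$.} Let $f=(1+p)(1-2N+2p)$ and $j=p-2N$. Then $v_0\ell=f+jq-q^2$, so
\[
v_0^2\ell^2=f^2+T,\qquad T=2fjq+(j^2-2f)q^2-2jq^3+q^4 .
\]
Modulo affine functions of $y$,
\[
f^2=N(13-20N+4N^2)y^2+4(3-2N)\alpha^3y^3+4N^2y^4 .
\]
The tensor $S=\chi(y)(dy\otimes dy)_0$ on $S_2$ has norm $(1-y^2)|\chi|/\sqrt2$ and double divergence $\frac12((1-y^2)^2\chi)''$. The latter equals $\Pi(f^2)$ if $\chi=N(c_0+c_1y+c_2y^2)$ with
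\[
c_0=\tfrac{13}6-\tfrac{14}5N+\tfrac23N^2,\qquad c_1=\tfrac25(3-2N)\alpha,\qquad c_2=\tfrac4{15}N .
\]
Here $c_0-c_2\ge0.566$ and $c_1^2\le0.16N(9-9.6N)$. Thus
\[
(1-y^2)|c_0+c_1y+c_2y^2|\le c_0+\frac{c_1^2}{4(c_0-c_2)}\le\tfrac{13}6-2.16N\le2.2(1-N).
\]
It follows that
\[
3\int rf^2=3\int\langle(\nabla_2^2v)_0,S\rangle\le4.67N(1-N)\sqrt{m_3\cH} .
\]
To estimate $T$ we compute
\begin{align*}
\|fj\|^2&=\tfrac95N^2(1-2N)^2+\tfrac13N(1-6.8N+4N^2)^2+\tfrac{16}{175}N^3\\
&\le0.029+0.538+0.020<0.77^2,\\
\|j^2-2f\|^2&=4+N^2(16N^2+24N-6.2)<3.01^2,\\
K\|j\|^2&=KN(\tfrac13+4N)<0.393^2 .
\end{align*}
Since $x$ and $y$ are independent,
\[
\|T\|\le\frac{1.54}{\sqrt3}\beta+\Big(\frac{3.01}{\sqrt5}+\frac{0.786}{\sqrt7}+\frac18\Big)K .
\]
With $\rho\le0.176$ this gives $3\int rT\le2.67\beta\rho+0.94K$.

{\it The remaining term.} We have $v+2v_0\le W$, where $W=4.2+2p+2q>0$. Moreover
\begin{align*}
W+6\ell&\le10.2+14\alpha-12\alpha^2+4\beta\le14.284+4\beta,\\
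W-6\ell&\le-1.8+12N+10\alpha+8\beta\le13.15-19.2\beta^2+8\beta\le14.284+4\beta .
\end{align*}
The inequality of arithmetic and geometric means for $W,3|\ell|,3|\ell|$ yields
\[
W\ell^2\le(14.284+4\beta)^3/243\le12(1+\beta).
\]
By convexity the last step need only be checked at $\beta=0$ and $\beta=0.613>\sqrt{3/8}$. So this term contributes at most $12\rho^2+2.12\beta\rho$.

Add the three contributions and use $4.79\beta\rho\le1.16K+5\rho^2$.
\qed

The upper and lower bounds can now be compared.

\begin{theorem}\label{unique}
Every metric of constant scalar curvature conformal to $g$ is a constant multiple of $g$.
\end{theorem}

\pf
Suppose first that $\gamma\ge\frac13$. Take $c=0.8$ in (\ref{obata}). Lemmas \ref{apriori} and \ref{test}, with (\ref{gam}) and (\ref{rem}), give
\begin{align*}
\mu&\ge-0.04+0.64N+3.072N^2-1.536N^3\\
&\qquad+4.26z+2.32K+10.08\cH-3.82N(1-N)\sqrt{\cH},\\
0.6\gamma&\le N+1.2z+2.2K+7.46\cH .
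\end{align*}
Subtract, and use $3.82N(1-N)\sqrt{\cH}\le2.62\cH+1.4N^2(1-N)^2$. As $N\le0.6$,
\begin{align*}
\mu-0.6\gamma&\ge-0.04-0.36N+N^2(1.672+1.264N-1.4N^2)\\
&\ge-0.04-0.36N+1.672N^2>-0.06 .
\end{align*}
The second inequality in (\ref{up}) then implies $P(\sqrt\gamma)<0$, where
\[
P(t)=0.2t^4-0.544t^3+0.4t^2+0.0204t-0.06 .
\]
But $P$ is concave on $[1/\sqrt3,1]$, with $P(1/\sqrt3)>0.002$ and $P(1)>0.016$. This is a contradiction.

Hence $\gamma<\frac13$. Now $N\le0.2$, $\hat v^2\le3.6$ and $m_3\le1.21$. By Lemma \ref{apriori} and (\ref{rem}),
\[
\eta\le0.6\gamma\rho+2.06\rho^2,\qquad \rho^2\le0.404\cH,\qquad \gamma'\le2z+\tfrac{11}3K+8.63\cH .
\]
Also $\gamma^2\le\frac{25}9N^2+\frac23\gamma'$ and $\gamma\rho\le\frac53N\rho+0.176\gamma'$. Since $C\ge\frac23$, the first inequality in (\ref{up}) gives
\begin{align*}
\mu&\le0.2\gamma+0.3\gamma^2+0.45\gamma\rho+1.55\rho^2\\
&\le\tfrac13N+0.84N^2+0.48\gamma'+0.75N\rho+1.55\rho^2\\
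&\le\tfrac13N+0.84N^2+z+1.76K+4.77\cH+0.48N\sqrt{\cH} .
\end{align*}
On the other hand, (\ref{obata}) with $c=1$ and Lemma \ref{test} give
\[
\mu\ge\tfrac13N+4.32N^2+5z+2.46K+9.14\cH-5.14N\sqrt{\cH} .
\]
Therefore
\[
3.48N^2-5.62N\sqrt{\cH}+4.37\cH+0.7K\le0 .
\]
Because $5.62^2<4\cdot3.48\cdot4.37$, we get $N=K=\cH=0$. Then $\rho=0$ by (\ref{rem}), so $v=1$.
\qed

\section{K\"ahler Yamabe Minimizers}

We return to an arbitrary minimal ruled surface. Let $\lambda_1(\Sigma)$ be the first positive eigenvalue of $(\Sigma,h)$. Let
\[
I=\inf_\Omega\frac{{\rm length}(\partial\Omega)}{\sqrt{{\rm area}(\Omega)\,{\rm area}(\Sigma\setminus\Omega)}}>0
\]
be its isoperimetric constant, the infimum being over proper open subsets with smooth boundary.

\begin{theorem}\label{main}
The surface $M={\mathbb P}(E)\to\Sigma$ admits a K\"ahler Yamabe minimizer if and only if $E$ is polystable. In that case the K\"ahler Yamabe minimizers are, up to scaling and biholomorphism, the following.
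\begin{enumerate}
\item[(i)] If $\Sigma$ has genus zero, they are the $g_\tau$ with $\frac12\le\tau\le2$. Each of them is, up to scale, the only metric of constant scalar curvature in its conformal class.
\item[(ii)] If $\Sigma$ has positive genus, they are the $g_\tau$ with $0<\tau\le\tau_*$, where
\begin{equation}\label{bounds}
3I^2-\kappa\le\tau_*\le\tfrac32\lambda_1(\Sigma)-\kappa .
\end{equation}
In every positive genus there is a $\Sigma$ for which the second inequality is strict for all polystable $E$.
\end{enumerate}
\end{theorem}

For the unit sphere both bounds in (\ref{bounds}) would equal $2$. In positive genus, $\tau\le\frac32\lambda_1(\Sigma)-\kappa$ is equivalent to $\lambda_1(M,g_\tau)\ge s/3$, because eigenfunctions with mean zero on the fibers have eigenvalue at least $2>s/3$. So the eigenvalue condition characterizes the minimizers in genus zero and in no other genus.

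\medskip
\pf
By Theorem \ref{csck} only the metrics $g_\tau$ need to be considered. In genus zero, interchanging the factors and rescaling replaces $\tau$ by $1/\tau$. Part (i) therefore follows from Theorems \ref{known}, \ref{sob} and \ref{unique}.

Let the genus be positive. If $\tau+\kappa\le0$ then $s\le0$, so $g_\tau$ is a minimizer. Otherwise it is a minimizer exactly when
\begin{equation}\label{ruled}
\|f\|_4^2\le\int\Big(f^2+\frac{3\tau}{\tau+\kappa}|\nabla_Ff|^2+\frac3{\tau+\kappa}|\nabla_\Sigma f|^2\Big)
\end{equation}
for all smooth $f>0$. Here $\nabla_F$ is the gradient along the unit fibers, and $\nabla_\Sigma$ is the horizontal gradient with respect to $h$. Both coefficients are continuous and non-increasing in $\tau$. So the admissible $\tau$ form an initial interval, closed in $(0,\infty)$.

For the lower bound we symmetrize one factor at a time, a device familiar from \cite{afp,pr}. First replace $f$ on every fiber by its symmetric decreasing rearrangement. The transition maps are rotations, so the result is a Lipschitz function on $S^2\times\Sigma$. Then rearrange this function on every slice $\{{\rm pt}\}\times\Sigma$ onto the unit sphere, preserving normalized measures.

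Neither step changes $L^p$ norms. Neither increases the Dirichlet integral transverse to the slices being rearranged: rearrangement is a contraction in $L^2$, and one applies this to difference quotients. Along the slices we use the P\'olya-Szeg\H{o} inequality, in the form of \cite{bbg}. It shows that the first step does not increase the Dirichlet integral, and that the second multiplies it by at most $I^{-2}$. Theorem \ref{sob} with $(a,b)=(2,1)$ now gives
\[
\|f\|_4^2\le\int\left(f^2+2|\nabla_Ff|^2+I^{-2}|\nabla_\Sigma f|^2\right).
\]
As $3\tau/(\tau+\kappa)\ge3$, this implies (\ref{ruled}) whenever $\tau+\kappa\le3I^2$.

For the upper bound take $f=1+\epsilon\phi$, where $\phi$ is a first eigenfunction of $\Sigma$. Then
\[
\|f\|_4^2=1+3\epsilon^2\int\phi^2+2\epsilon^3\int\phi^3+O(\epsilon^4).
\]
So (\ref{ruled}) requires $3\lambda_1(\Sigma)\ge2(\tau+\kappa)$, and in case of equality also $\int\phi^3=0$. On the hexagonal torus choose three shortest dual lattice vectors with sum zero. The sum $\phi$ of the corresponding cosines has $\int\phi^3=\frac32$, so the upper bound is strict there.

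In genus at least two, choose a pants decomposition containing a non-separating geodesic. Let its length $\epsilon$ tend to zero, keeping the other Fenchel-Nielsen coordinates fixed. By the collar lemma the lengths of all other simple closed geodesics stay bounded below. By \cite{swy}, $\lambda_1(\Sigma)$ is at least a constant, depending on the genus, times the least total length of a separating system of disjoint simple closed geodesics. Hence $\lambda_1(\Sigma)$ stays bounded below, and so does $\tau+\kappa$ for $\tau=\frac32\lambda_1(\Sigma)-\kappa$.

Let $f=\max(1-d,0)$, where $d$ is the distance in $\Sigma$ from the short geodesic. For this $\tau$ the left hand side of (\ref{ruled}) has order $\sqrt\epsilon$, while the right hand side is $O(\epsilon)$. Since (\ref{ruled}) would extend to $f$ by approximation, it fails for small $\epsilon$.
\qed

The {\it Yamabe invariant} ${\cal Y}$ of a manifold is the supremum of its Yamabe constants. LeBrun \cite{leb97} proved that ${\cal Y}(\CP_2)=12\sqrt2\pi$.

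\begin{corollary}
${\cal Y}(S^2\times S^2)>12\sqrt2\pi$. The same holds for every connected sum of copies of $S^2\times S^2$.
\end{corollary}

\pf
The constant $Y_{[g_\tau]}$ is the minimum, over $\|f\|_4=1$, of
\[
Q_\tau(f)=8\pi\sqrt\tau\int\left(3|\nabla_1f|^2+3\tau^{-1}|\nabla_2f|^2+(1+\tau^{-1})f^2\right).
\]
By Theorem \ref{main}, $Y_{[g_2]}=Q_2(1)=12\sqrt2\pi$. Positive minimizers $f_\tau$ of $Q_\tau$ are bounded in $H^1$ as $\tau\downarrow2$, so they form a minimizing family for $Q_2$. Since $Y_{[g_2]}$ is less than the Yamabe constant $8\sqrt6\pi$ of the round $S^4$, such a family subconverges strongly in $H^1$ to a minimizer; this is the standard consequence of Aubin's sharp Sobolev inequality \cite{aub,lp}. By Theorem \ref{unique} the limit is $1$. Hence
\[
Y_{[g_\tau]}-Y_{[g_2]}\ge Q_\tau(f_\tau)-Q_2(f_\tau)=(\tau-2)\Big(\frac{d}{d\tau}Q_\tau(1)\Big|_{\tau=2}+o(1)\Big).
\]
The derivative of $Q_\tau(1)=8\pi(\tau^{1/2}+\tau^{-1/2})$ at $\tau=2$ is positive, which proves the first claim. The second follows from Kobayashi's inequality ${\cal Y}(M_1\#M_2)\ge\min({\cal Y}(M_1),{\cal Y}(M_2))$ for manifolds with non-negative invariants \cite{kob}.
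\qed

\begin{thebibliography}{99}
\bibitem{afp} K. Akutagawa, L. Florit and J. Petean, {\it On Yamabe constants of Riemannian products}, Comm. Anal. Geom. 15 (2007).
\bibitem{atf} V. Apostolov and C. W. T{\o}nnesen-Friedman, {\it A remark on K\"ahler metrics of constant scalar curvature on ruled complex surfaces}, Bull. London Math. Soc. 38 (2006); arXiv:math/0411271, Theorem 2 and Remark 1.
\bibitem{aub} T. Aubin, {\it \'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl. 55 (1976).
\bibitem{bbg} P. B\'erard, G. Besson and S. Gallot, {\it Sur une in\'egalit\'e isop\'erim\'etrique qui g\'en\'eralise celle de Paul L\'evy-Gromov}, Invent. Math. 80 (1985).
\bibitem{besse} A. Besse, {\it Einstein Manifolds}, Springer, 1987.
\bibitem{bvv} M.-F. Bidaut-V\'eron and L. V\'eron, {\it Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. 106 (1991).
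\bibitem{bwz} C. B\"ohm, M. Wang and W. Ziller, {\it A variational approach for compact homogeneous Einstein manifolds}, Geom. Funct. Anal. 14 (2004).
\bibitem{bdb} D. Burns and P. de Bartolomeis, {\it Stability of vector bundles and extremal metrics}, Invent. Math. 92 (1988).
\bibitem{kob} O. Kobayashi, {\it Scalar curvature of a metric with unit volume}, Math. Ann. 279 (1987).
\bibitem{leb95} C. LeBrun, {\it Polarized 4-manifolds, extremal K\"ahler metrics, and Seiberg-Witten theory}, Math. Res. Lett. 2 (1995).
\bibitem{leb97} C. LeBrun, {\it Yamabe constants and the perturbed Seiberg-Witten equations}, Comm. Anal. Geom. 5 (1997).
\bibitem{leb21} C. LeBrun, {\it On the scalar curvature of 4-manifolds}, arXiv:2105.10785.
\bibitem{leb23} C. LeBrun, {\it Yamabe invariants, homogeneous spaces, and rational complex surfaces}, SIGMA 19 (2023), 027.
\bibitem{lp} J. Lee and T. Parker, {\it The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987).
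\bibitem{ns} M. S. Narasimhan and C. S. Seshadri, {\it Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965).
\bibitem{ob} M. Obata, {\it The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971).
\bibitem{pet} J. Petean, {\it Metrics of constant scalar curvature conformal to Riemannian products}, Proc. Amer. Math. Soc. 138 (2010); arXiv:0812.4328.
\bibitem{pr} J. Petean and J. M. Ruiz, {\it Isoperimetric profile comparisons and Yamabe constants}, arXiv:1010.3642.
\bibitem{swy} R. Schoen, S. Wolpert and S.-T. Yau, {\it Geometric bounds on the low eigenvalues of a compact surface}, Proc. Sympos. Pure Math. 36 (1980).
\bibitem{tf} C. W. T{\o}nnesen-Friedman, {\it K\"ahler Yamabe minimizers on minimal ruled surfaces}, arXiv:math/9812070.
\bibitem{via} J. Viaclovsky, {\it Critical metrics for Riemannian curvature functionals}, arXiv:1405.6080.
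\end{thebibliography}

\end{document}
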